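\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsthm,amssymb,mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
{\theoremstyle{definition} \newtheorem{defin}[theorem]{Definition}}
{\theoremstyle{remark} \newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}}

\newcommand{\Abb}{{\mathbb{A}}}
\newcommand{\Cbb}{{\mathbb{C}}}
\newcommand{\Fbb}{{\mathbb{F}}}
\newcommand{\Pbb}{{\mathbb{P}}}
\newcommand{\Qbb}{{\mathbb{Q}}}
\newcommand{\Rbb}{{\mathbb{R}}}
\newcommand{\Zbb}{{\mathbb{Z}}}
\newcommand{\cB}{{\mathscr B}}
\newcommand{\cF}{{\mathscr F}}
\newcommand{\cM}{{\mathscr M}}
\newcommand{\cP}{{\mathscr P}}
\newcommand{\cW}{{\mathscr W}}
\newcommand{\eorb}{e_{\mathrm{orb}}}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
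\DeclareMathOperator{\Sing}{Sing}

\newcommand{\qede}{\hfill$\lrcorner$}

\title[Euler characteristics and solvable covers]{
Sectional Euler characteristics with finite coefficients
and solvable covers of the plane
}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Galois group of a solvable cover of the complex projective plane,
branched along an irreducible curve with nodes and cusps, is generated by $59$
elements, whatever the degree of the curve. For an irreducible curve of degree $d$
and class $d^*$ with arbitrary singularities, $\lceil d^2/(d+d^*)\rceil$ generators
suffice, and this bound is attained.

These results come from an inequality for local systems with coefficients in a field
of positive characteristic. The same inequality shows that the polar degrees of a
simple perverse sheaf on projective space, defined by Euler characteristics of general
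linear sections, are log-concave for coefficients of any characteristic.
\end{abstract}

\maketitle


\section{Introduction}\label{intro}

\subsection{}\label{introgen}
The Euler characteristics of the general linear sections of a projective variety
determine the degrees of its Chern-Schwartz-MacPherson class, and for a hypersurface
they determine the degrees of the polar map (\cite{Al}, \cite{DP}, \cite{Huh}). They
are alternating sums, and one would not expect them to say much about a single
cohomology group, let alone a fundamental group. The purpose of this paper is to show
that they do, once local coefficients of positive characteristic are allowed.

All varieties are complex. Let $C\subseteq \Pbb^2$ be an irreducible curve of degree
$d$. Its class $d^*$, the number of tangent lines through a general point, is an
invariant of the kind just mentioned: $2d-d^*$ is the Euler characteristic of $C$, with
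each point counted with its multiplicity. The finite quotients of the group
$\pi_1(\Pbb^2\smallsetminus C)$ are the Galois groups of the covers of the plane
branched along $C$, whose study goes back to Zariski (\cite{Za}). A general line
provides $d$ generators for these groups. The solvable ones need far fewer.

\begin{theorem}\label{main}
Let $C\subseteq\Pbb^2$ be an irreducible curve of degree $d$ and class $d^*$, and let
$Q$ be a finite solvable quotient of $\pi_1(\Pbb^2\smallsetminus C)$.
\begin{itemize}
\item[(i)] $Q$ can be generated by $\lceil d^2/(d+d^*)\rceil$ elements.
\item[(ii)] If the singularities of $C$ are nodes and ordinary cusps, then $Q$ can be
generated by $59$ elements.
\end{itemize}
\end{theorem}

Equivalently, these numbers bound the number of topological generators of the
prosolvable completion of $\pi_1(\Pbb^2\smallsetminus C)$. Neither bound involves the
derived length of $Q$ or the primes dividing its order. The bound in (i) is attained
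(Example~\ref{sextics}). If `solvable' is dropped from (ii), no constant works
(Example~\ref{scroll}). We do not expect $59$ to be optimal.

The classical invariant in this subject is the Alexander polynomial (\cite{Li}), which
records information on the metabelian quotients. For a curve with nodes and cusps it
equals $(t^2-t+1)^b$, and there is then a metabelian quotient requiring $b+1$
generators. The bounds on $b$ obtained by Cogolludo-Agust\'in and Libgober (\cite{CL})
and by Kloosterman (\cite{Kl}) grow linearly with $d$. To treat all solvable quotients
one has to bound $H^1$ with coefficients in modules of every rank, over fields whose
characteristic may divide the order of the monodromy group. We do this in
Proposition~\ref{H1}.

\subsection{}\label{introlc}
That bound is closely related to a log-concavity statement, which makes sense in every
dimension. Let $\varphi$ be a constructible function on $\Pbb^n$, and let
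$\emptyset=L_{-1}\subset L_0\subset\cdots\subset L_n$ be a general flag of linear
subspaces. Integrating with respect to the Euler characteristic, set
\[
g_i(\varphi):=(-1)^{n-i}\int_{L_i\smallsetminus L_{i-1}}\varphi\, d\chi\quad,
\]
and $g_{-1}(\varphi):=0$. If $(-1)^n\varphi$ is the indicator function of the complement
of a hypersurface, these are the degrees of the polar map, and Huh proved that they
form a log-concave sequence (\cite{Huh}). Aluffi extended the definition to complements
of arbitrary subschemes, and found that the resulting numbers can be negative
(\cite{Al}, \S3.3). Positivity and log-concavity do persist in any codimension if
indicator functions are replaced by simple perverse sheaves.

Let $K$ be an algebraically closed field, and let $\cP$ be a perverse sheaf of
$K$-vector spaces on $\Pbb^n$. Denote by $\varphi_\cP(p)$ the Euler characteristic of
the stalk of $\cP$ at $p$. The {\em polar degrees\/} of $\cP$ are the numbers
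\[
a_i(\cP):=g_i(\varphi_\cP)+g_{i-1}(\varphi_\cP)\quad,\quad i=0,\dots,n\quad.
\]
For the constant perverse sheaf on a nonsingular variety they are the degrees of the
classical polar loci.

\begin{theorem}\label{logconc}
Let $\cP$ be a simple perverse sheaf on $\Pbb^n$, with coefficients in an algebraically
closed field of any characteristic. Then the numbers $a_i=a_i(\cP)$ are nonnegative, and
\[
a_{i-1}\,a_{i+1}\le a_i^2\qquad\text{for $0<i<n$.}
\]
\end{theorem}

Our interest is in positive characteristic, where there is no associated $D$-module and
no Hodge theory. For instance, the theorem applies to the mod~$\ell$ intersection
cohomology of the general linear sections of any irreducible projective variety
(Example~\ref{IH}). We will prove a finer statement, Theorem~\ref{twisted}, which
includes Huh's inequalities for hypersurfaces.

\subsection{}
Both theorems follow from one inequality on the monodromy of a local system along a
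general pencil of lines (Proposition~\ref{key}). Its source is a Bogomolov inequality.
For filtered local systems of {\em complex\/} vector spaces, such an inequality was
proposed by Simpson (\cite{Si}) and proved by Mochizuki (\cite{Mo}, Corollary~6.8). We
need a version in which the vector spaces are defined over a finite field, while the
surface is still complex. Knowing no published reference, we prove it
in~\S\ref{BGS}.

The proof uses the theory of Gromov and Schoen (\cite{GS}) and Siu's integration by
parts (\cite{Siu}). Stability enters through a rescaling argument of the type familiar
from the work of Uhlenbeck--Yau and Simpson. Harmonic maps of logarithmic growth into
buildings were studied, with other asymptotics, in \cite{BDDM}. Among earlier uses of
quadratic inequalities in related problems, we mention the applications of the Hodge
index theorem to covers by Nori (\cite{No}) and Kulikov (\cite{Ku}), and Panov's
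application of parabolic bundles to line arrangements (\cite{Pa}).

Pencils are treated in~\S\ref{pencils}. Theorem~\ref{main} is proved
in~\S\ref{solv}, with the help of a counting argument of Gasch\"utz (\cite{Ga}) and of
Langer's orbifold Miyaoka--Yau inequality (\cite{La}). Theorem~\ref{logconc} is proved
in~\S\ref{perv}.


\section{Bogomolov and Gromov--Schoen}\label{BGS}

\subsection{Labeled divisors}
In this section $Y$ is a nonsingular connected projective surface, $H$ is a nef class
on $Y$ with $H^2>0$, and $V$ is a vector space of dimension $r\ge 1$ over a finite
field~$k$.

\begin{defin}
A {\em $V$-labeled divisor\/} on $Y$ is a collection of effective (possibly zero)
$\Qbb$-divisors $D_W$, indexed by the subspaces $W\subseteq V$, such that $D_W$ and
$D_{W'}$ have disjoint supports unless $W\subseteq W'$ or $W'\subseteq W$. The
{\em degree\/} of a subspace $U\subseteq V$ is
\[
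\deg U:=\sum_W (D_W\cdot H)\,\dim (W\cap U)\quad.
\]
The labeled divisor is {\em semistable\/} if $\deg U\le \frac{\dim U}{r}\deg V$ for all
$U$.
\qede\end{defin}

\begin{prop}\label{bog}
For a semistable $V$-labeled divisor,
\begin{equation}\label{bogeq}
\sum_{W,W'} (D_W\cdot D_{W'})\,\dim(W\cap W')\le \frac{(\deg V)^2}{r\,H^2}\quad.
\end{equation}
\end{prop}

For $r=1$ this is the Hodge index theorem. The proof, by induction on $r$, occupies the
rest of the section.

Suppose first that $\deg U=\frac{\dim U}r\deg V$ for some $U\ne 0,V$. Replacing each
label $W$ by $W\cap U$, resp., by $(W+U)/U$, gives a $U$-labeled, resp., $V/U$-labeled
divisor. Both are semistable, with the same ratio of degree to dimension as $V$. Only
nested pairs $W,W'$ contribute to the left-hand side of \eqref{bogeq}, so
\eqref{bogeq} is the sum of the inequalities for $U$ and $V/U$.

We may therefore assume that the semistability inequalities are strict for all
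$U\ne0,V$. There are finitely many of them, so they remain strict when $H$ is replaced
by the class of a nearby K\"ahler form $\omega$. Write
\[
\langle W,U\rangle:=\dim(W\cap U)-\frac{\dim W\,\dim U}{r}\quad.
\]
This vanishes if $W$ or $U$ equals $0$ or $V$, and for the rest of the section all
subspaces are taken to be proper and nonzero. Our assumption is now
\begin{equation}\label{stable}
\sum_W (D_W\cdot\omega)\,\langle W,U\rangle<0\qquad\text{for all $U$.}
\end{equation}
By the Hodge index theorem for $\sum (\dim W) D_W$, it is enough to prove that
\begin{equation}\label{goal}
\sum_{W,W'}(D_W\cdot D_{W'})\,\langle W,W'\rangle\le 0\quad.
\end{equation}

\subsection{The building}\label{building}
Let $\cB$ be the set of formal sums $v=\sum t_W(v)\,v_W$ with real coefficients
$t_W(v)\ge0$, such that the subspaces with $t_W(v)>0$ form a chain. This is the cone
over the Tits building of $V$; see \cite{AB}. It is the union of finitely many
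simplicial cones, the {\em chambers.}

The sums involving only the coordinate subspaces for a given basis of $V$ form an
{\em apartment.} We identify it with the hyperplane $\sum x_i=0$ in $\Rbb^r$, by sending
$v_W$ to the orthogonal projection of the indicator vector of $W$. Any two chambers lie
in an apartment, and any two apartments are related by a linear isometry fixing their
intersection. The resulting path metric on $\cB$ is CAT(0), and apartments are
isometrically embedded. In particular the scalar product $\langle v,v'\rangle$ of two
points of $\cB$ is well defined, it is bilinear on pairs of chambers, and
$\langle v_W,v_U\rangle=\langle W,U\rangle$. The functions $t_W$ and
$\langle v_W,\cdot\,\rangle$ are Lipschitz.

Let $\sigma$ be a chain of subspaces. Denote by $E_\sigma$ the Euclidean space spanned
by the $v_W$, $W\in\sigma$, and by $\cB_\sigma$ the product of the buildings of the
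successive quotients of~$\sigma$. A flag in $V$ induces flags in these quotients, and
this gives a map
\[
(p_\sigma,q_\sigma):\cB\to E_\sigma\times\cB_\sigma\quad,
\]
where $\langle p_\sigma(v),v_W\rangle=\langle v,v_W\rangle$ and $q_\sigma(v_W)=0$ for
$W\in\sigma$. It is a linear isometry on each apartment containing the $v_W$,
$W\in\sigma$. These apartments cover $\cB$, so the map is $1$-Lipschitz. On the
{\em star\/} $\{v\,|\,t_W(v)>0\text{ for all }W\in\sigma\}$ it is a locally isometric
open embedding.

\subsection{Harmonic maps}\label{harm}
We give $Y$ the metric $\omega$, with Laplacian $\Delta=\operatorname{div}\nabla$, and
write $E(u)=\int|\nabla u|^2$. A map is {\em harmonic\/} if it locally minimizes $E$.
Our targets will be products of Euclidean spaces and buildings such as $\cB$. Since $k$
is finite, a ball about the origin in $\cB$ is homothetic to a ball in the locally
finite Bruhat--Tits building of $\mathrm{SL}_r(k((t)))$. We will use the following
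facts.

\begin{itemize}
\item[(H1)] The Dirichlet problem has a minimizing solution, with values in any closed
ball containing the boundary values. Minimizers are locally Lipschitz, with constants
controlled by the energy, and locally uniform limits of minimizers of bounded energy
are harmonic (\cite{KS1}, Theorems~2.2 and~2.4.6; \cite{KS2}, Theorem~3.11).
\item[(H2)] If $u$ is harmonic, then $\Delta |u|^2\ge 2|\nabla u|^2$ weakly (\cite{GS},
Proposition~2.2).
\item[(H3)] Let $u,u'$ be bounded maps of finite energy, with $u$ minimizing. Assume
that $E(v)\ge E(u')-A\int\dist(v,u')$ for all $v$ agreeing with $u'$ outside a compact
set. Then $\Delta\dist(u,u')^2\ge -A\dist(u,u')$ weakly. (Move $u$ and $u'$ towards
each other by the fraction $\epsilon\eta$ of the geodesic joining them, where
$\eta\ge0$ is a test function; apply \cite{KS1}, Lemma~2.4.2, and let $\epsilon\to0$.)
\item[(H4)] Outside a closed set $S$ of Hausdorff codimension $\ge2$, a harmonic map $u$
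locally takes values in an apartment. On any compact subdomain there are Lipschitz
functions $0\le\psi_j\le1$, vanishing near $S$ and tending to $1$ off $S$, such that
$\int|\nabla\nabla u|\,|\nabla\psi_j|\to0$ (\cite{GS}, Theorem~6.4).
\end{itemize}

We need two local complements to (H4). Applying it to $(u,h)$, where $h$ is a harmonic
function with nonvanishing Hessian, we may also assume that $\int|\nabla\psi_j|\to0$.
Next, $|\nabla\nabla u|$ is locally square integrable. Indeed, off $S$ the Bochner
formula gives $\Delta|\nabla u|^2\ge2|\nabla\nabla u|^2-A$ for a constant $A$. For a
cutoff function $\eta$, it follows that
\[
\int\eta^2\psi_j|\nabla\nabla u|^2\le A'+A'\int\big(\eta^2|\nabla\psi_j|
+\eta\,\psi_j|\nabla\eta|\big)\,|\nabla\nabla u|\quad.
\]
The last term can be absorbed in the left-hand side, which is thus bounded in~$j$.

\subsection{A map with logarithmic growth}
Let $D$ be the union of the supports of the $D_W$; we may assume $D\neq\emptyset$. For
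$D_W=\sum m_iD_i$, choose a smooth function $\phi_W\ge0$ on the complement of $D_W$,
equal near $D_W$ to $-\sum m_i\log\|s_i\|^2$, where $s_i$ is the section defining~$D_i$.
We take the supports so small that those of $\phi_W$ and $\phi_{W'}$ meet only if $W$
and $W'$ are nested. Then
\[
u_0:=\sum_W\phi_W\,v_W
\]
is a map $Y\smallsetminus D\to\cB$, and $|u_0|$ is integrable. By the Poincar\'e--Lelong
formula, $dd^c\phi_W$ extends to a smooth form $\xi_W$ on $Y$ representing the class of
$D_W$. Hence $\Delta\phi_W$ extends to a smooth function $\rho_W$, and
$\int\rho_W=c\,D_W\cdot\omega$ for a universal constant $c>0$.

\begin{lemma}\label{exist}
There is a harmonic map $u:Y\smallsetminus D\to\cB$ such that $\dist(u,u_0)$ is bounded.
\end{lemma}

\begin{proof}
For a map $v$ to $\cB$ of locally finite energy, let
\[
e(v):=|\nabla v|^2-2\sum_W\nabla\langle v_W,v\rangle\cdot\nabla\phi_W+|\nabla u_0|^2\quad.
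\]
Near a given point, the $W$ with $\phi_W\not\equiv0$ form a chain $\sigma$, and the sum
is the scalar product of $\nabla(p_\sigma\circ v)$ and $\nabla u_0$. As $p_\sigma$ is
$1$-Lipschitz,
\begin{equation}\label{epos}
e(v)\ge(|\nabla v|-|\nabla u_0|)^2\quad.
\end{equation}
Exhaust $Y\smallsetminus D$ by relatively compact smooth domains $Y_j$, $j\ge1$. If
$v=u_0$ on $\partial Y_j$, integration by parts on $Y_j$ gives
\begin{equation}\label{eint}
\int e(v)=E(v)-E(u_0)+2\sum_W\int\big(\langle v_W,v\rangle-\langle v_W,u_0\rangle\big)\rho_W\quad.
\end{equation}
In particular $E(v)\ge E(u_0)-A\int\dist(v,u_0)$, with $A$ independent of $j$.

Let $u_j$ be the minimizer on $Y_j$ with boundary values $u_0$, extended by $u_0$
outside~$Y_j$. Set $f_j=\dist(u_j,u_0)$ and $M_j=\sup f_j<\infty$. Since
$E(u_j)\le E(u_0)$, \eqref{eint} gives
\begin{equation}\label{ebound}
0\le\int e(u_j)\le2\sum_W\int\big(\langle v_W,u_j\rangle-\langle v_W,u_0\rangle\big)\rho_W
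=O(M_j)\quad.
\end{equation}
By (H3), $\Delta f_j^2\ge-AM_j$ on $Y_j$. This holds weakly on all of $Y$, because
$f_j^2$ is nonnegative and vanishes on $\partial Y_j$ and outside $Y_j$. Integrating
against a nonnegative Green function of $Y$, we obtain
\begin{equation}\label{mean}
M_j^2\le\frac1{\operatorname{vol}Y}\int_Yf_j^2+O(M_j)\quad.
\end{equation}

Suppose that $M_j\to\infty$ along a subsequence. By \eqref{mean}, $f_j/M_j\to1$ in
$L^2$. By \eqref{epos} and \eqref{ebound}, the energy of the rescaled maps $u_j/M_j$
tends to $0$ on compact subsets of the connected manifold $Y\smallsetminus D$. Also,
$|u_j|/M_j\le1+|u_0|/M_j$. By the Poincar\'e inequality, a subsequence of $u_j/M_j$
converges almost everywhere to a constant $v\in\cB$, and $|v|=1$. Dividing
\eqref{ebound} by $M_j$ and using dominated convergence, we find
\[
\sum_W(D_W\cdot\omega)\,\langle v_W,v\rangle\ge0\quad.
\]
Since $v=\sum t_U(v)\,v_U\ne0$, this contradicts \eqref{stable}.

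Thus the $M_j$ are bounded. By \eqref{epos} and \eqref{ebound}, so are the energies of
the $u_j$ on compact sets. By (H1), a subsequence converges to the required map.
\end{proof}

\subsection{Proof of Proposition~\ref{bog}}
We have $t_W(u_0)=\phi_W$, so Lemma~\ref{exist} implies that $t_W(u)>0$ near $D_W$.
Shrinking the supports of the $\phi_W$ changes $u_0$ by a bounded amount. We may
therefore assume that $t_W(u)>0$ on a neighborhood of the support of $\phi_W$ (off~$D$).

Let $y\in Y$, and let $\sigma$ be the chain of those $W$ for which $y$ is in the support
of $\phi_W$. If $\Omega$ is a small ball about $y$, then $u$ maps
$\Omega\smallsetminus D$ to the star of $\sigma$. Hence $p_\sigma\circ u$ and
$q_\sigma\circ u$ are harmonic there. The two maps
\[
u':=p_\sigma\circ u-\sum_{W\in\sigma}\phi_Wv_W\quad,\quad u'':=q_\sigma\circ u
\]
are bounded, by Lemma~\ref{exist}. We claim that they extend across $D$, which has
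capacity zero. The Laplacian of $u'$ is $-\sum\rho_Wv_W$, so $u'$ extends to a smooth
map. By (H2), applied with cutoff functions along $D$ of bounded energy, $u''$ has
finite energy (after shrinking $\Omega$). Let $\tilde u$ be the minimizer on $\Omega$
with the same boundary values. By (H3) the bounded function $\dist(u'',\tilde u)^2$ is
subharmonic off $D$, hence on $\Omega$. It vanishes on the boundary, so
$u''=\tilde u$.

Now work near a point of $Y\smallsetminus D$ at which $u$ takes values in an apartment.
This apartment contains $v_W$ whenever $\phi_W\not\equiv0$ near the point. So we may
form the vector-valued forms
\[
\theta:=d^cu-\sum_W d^c\phi_W\,v_W\quad,\quad\Xi:=\sum_W\xi_W\,v_W\quad,
\]
which satisfy $dd^cu=d\theta+\Xi$. The scalar $3$-form
$\beta:=\langle\theta\wedge(d\theta+2\,\Xi)\rangle$ does not depend on the apartment, and
\begin{equation}\label{siu}
\langle dd^cu\wedge dd^cu\rangle=d\beta+\sum_{W,W'}\langle W,W'\rangle\,\xi_W\wedge\xi_{W'}
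\end{equation}
almost everywhere on $Y$. The components of $u$ are harmonic functions, so those of
$dd^cu$ are primitive real $(1,1)$-forms. Thus the left-hand side of \eqref{siu} is
pointwise $\le0$.

On a ball $\Omega$ as above we have $\theta=(d^cu',d^cu'')$. Therefore $\beta$ is smooth
off the singular set of $u''$, and
\[
|\beta|=O(1+|\nabla\nabla u''|)\quad,\quad |d\beta|=O(1+|\nabla\nabla u''|^2)\quad.
\]
By~\S\ref{harm}, both forms are locally integrable, and $\int|d\psi_j\wedge\beta|\to0$.
Stokes' theorem for $\eta\,\psi_j\beta$ then gives
$\int\eta\,d\beta=-\int d\eta\wedge\beta$ for every smooth $\eta$ with compact support
in $\Omega$. Summing over a partition of unity, $\int_Yd\beta=0$. Integrating
\eqref{siu} now yields \eqref{goal}, and the proposition is proved.
\qed


\section{Pencils of lines}\label{pencils}

\subsection{The inequality}\label{setup}
Let $C\subseteq\Pbb^2$ be a reduced curve of degree $d$, and choose general affine
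coordinates $(x,y)$. Then the line at infinity is transversal to $C$, the common point
of the vertical lines is not on $C$, and vertical tangents occur only at nonsingular
points which are not flexes. We call a point of $C$ {\em special\/} if it is singular or
has a vertical tangent. We set $\epsilon_p=1$ in the first case and
$\epsilon_p=\frac12$ in the second.

Let $V$ be a representation of $\pi_1(\Abb^2\smallsetminus C)$, of dimension $r\ge1$
over an algebraically closed field $K$. We assume that a loop around the line at
infinity acts as a scalar. For a meridian $\gamma$ of $C$, let
\[
F(\gamma):=\im(\gamma-1)\subseteq V\quad.
\]
The meridians $\gamma_1,\dots,\gamma_d$ in a geometric basis for a general vertical line
generate the group. We let $\delta:=\sum_a\dim F(\gamma_a)$.

For a special point $p$, take a nearby vertical line and a small disc in it, containing
the points of $C$ that tend to $p$. Summing over a geometric basis of meridians in this
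disc, let
\[
\delta_p:=\sum\dim F(\gamma)\quad,\quad w_p:=\dim\sum F(\gamma)\quad.
\]
Thus $w_p\le\delta_p$. At a vertical tangent the two meridians are equal in the
fundamental group, so $\delta_p=2w_p$. Points with $\delta_p=0$ are omitted from the
sum below.

\begin{prop}\label{key}
Assume that every invariant subspace $U\subseteq V$ satisfies
\begin{equation}\label{ss}
\sum_{a=1}^d\dim(F(\gamma_a)\cap U)\le\frac{\dim U}r\,\delta\quad.
\end{equation}
Then
\begin{equation}\label{keyeq}
\delta+\sum_{p\ \mathrm{special}}\epsilon_p\,\frac{\delta_p}{w_p}\,(\delta_p-w_p)
\le\frac{\delta^2}r\quad.
\end{equation}
\end{prop}

\subsection{Reduction to a finite field}
The representation is defined over a finitely generated subring $R\subseteq K$. After
localizing $R$, the finitely many subspaces $F(\gamma)$ and $\sum F(\gamma)$ used above
form subbundles over $\operatorname{Spec}R$, compatibly with base change. The invariant
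subspaces violating \eqref{ss} form closed subsets of the Grassmannians over $R$. Their
images in $\operatorname{Spec}R$ are closed, and miss the generic point. Reducing at a
closed point outside these images, we may assume that $V$ is a vector space over a
finite field.

The image $\Gamma$ of the fundamental group in $\PGL(V)$ is then finite, and it is a
quotient of $\pi_1(\Pbb^2\smallsetminus C)$.

\subsection{Construction of a labeled divisor}
Blow up the common point of the vertical lines, obtaining a ruled surface over the
$x$-line $\Pbb^1$. Pull it back by a Galois cover $B\to\Pbb^1$, of some degree $N$, over
which $C$ splits into $d$ sections $\Sigma_1,\dots,\Sigma_d$. Let $H$ denote the
pull-back of the class of a line, on this and on all later surfaces. The $\Sigma_a$ are
disjoint from the preimage of the exceptional curve, so they are numerically equivalent
to $H$:
\[
\Sigma_a^2=\Sigma_a\cdot H=H^2=N\quad.
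\]

Blow up points lying on two or more of the sections, and repeat until their proper
transforms $\tilde\Sigma_a$ are disjoint. Call the resulting surface $Z$. For each
center $q$, let $I_q$ be the set of indices of the sections through $q$, and let $e_q$
be the total transform in $Z$ of the exceptional curve. The $e_q$ are mutually
orthogonal, $e_q^2=-1$, and
\[
\tilde\Sigma_a=\Sigma_a-\sum_{q\,:\,a\in I_q}e_q\quad.
\]
The supports of $e_q$ and $e_{q'}$ meet only if one of the centers is infinitely near
to the other, and $\tilde\Sigma_a$ meets $e_q$ only if $a\in I_q$.

The point $q$ lies on a section, so the projection to $B$ is smooth at $q$. Take a small
bidisc about $q$ adapted to this projection, and remove from it the sections and the
fiber through $q$. What remains is fibered over a punctured disc, and the fiber is a
disc with $|I_q|$ punctures. The fundamental group of the fiber is normal in that of the
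total space. The span of the subspaces $\im(g-1)$, for $g$ in this normal subgroup, is
therefore invariant. It defines a local subsystem $\cW_q$ of $V$ near $e_q$, away from a
divisor. This span is the sum of the $F(\gamma)$ over a geometric basis of the fiber.
We denote its dimension by $w_q$, and we set
\[
\delta_a:=\dim F(\gamma_a)\quad,\quad \delta_q:=\sum_{a\in I_q}\delta_a\ge w_q\quad.
\]
In the same way, $F(\gamma_a)$ defines a local subsystem $\cF_a$ near $\tilde\Sigma_a$,
away from a divisor. By construction $\cF_a\subseteq\cW_q$ if $a\in I_q$, and
$\cW_{q'}\subseteq\cW_q$ if $q'$ is infinitely near to $q$.

Let $\pi:Y\to Z$ be a resolution of the $\Gamma$-cover of $Z$. It is connected, since the
$\gamma_a$ generate $\Gamma$. On $Y$ the monodromy of $V$ is scalar, so a local
subsystem over a connected open set is just a subspace of $V$. Removing a divisor does
not disconnect an open subset of~$Y$. Hence each connected component of
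$\pi^*\tilde\Sigma_a$ receives a label $W\subseteq V$ of dimension $\delta_a$, and each
connected component of $\pi^*e_q$ receives a label of dimension $w_q$. Components that
meet have nested labels. For rational numbers $t_q\ge0$, collecting the terms of
\[
\sum_a\pi^*\tilde\Sigma_a+\sum_qt_q\,\pi^*e_q
\]
according to their labels thus gives a $V$-labeled divisor $(D_W)$.

\subsection{Proof of Proposition~\ref{key}}
The only components with nonzero $H$-degree are those dominating some $\tilde\Sigma_a$.
For each $a$, they are permuted transitively by $\Gamma$, and their total degree is
$N|\Gamma|$. Therefore
\[
\deg U=N\sum_a\sum_{g\in\Gamma}\dim(gF(\gamma_a)\cap U)\quad.
\]
This function is $\Gamma$-invariant, and
$\deg(U+U')+\deg(U\cap U')\ge\deg U+\deg U'$. So among the subspaces maximizing
$\deg U/\dim U$ there is a largest one, and it is invariant. By \eqref{ss}, the labeled
divisor is semistable.

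Apply Proposition~\ref{bog}. We have $\deg V=N|\Gamma|\,\delta$, and $H^2=N|\Gamma|$ on
$Y$. Since labels of components that meet are nested, each ordered pair of divisors
among the $\tilde\Sigma_a$ and $t_qe_q$ contributes to the left-hand side of
\eqref{bogeq} its intersection number on $Z$, times $|\Gamma|$, times the smaller of the
two ranks. Dividing by $|\Gamma|$, we get
\[
N\delta-\sum_q\delta_q+\sum_q(2t_q\delta_q-t_q^2w_q)\le N\,\frac{\delta^2}r\quad.
\]
Centers with $\delta_q=0$ contribute nothing. For the others choose $t_q=\delta_q/w_q$:
\begin{equation}\label{cluster}
N\delta+\sum_q\frac{\delta_q}{w_q}\,(\delta_q-w_q)\le N\,\frac{\delta^2}r\quad.
\end{equation}

All terms of the sum are nonnegative. Let $p$ be a special point, and let $m$ be the
ramification index of $B$ over $x(p)$. The roots $y(x)$ of the equation of $C$ that tend
to $p$ differ from one another by $O(|x-x(p)|^{\epsilon_p})$. So over each of the $N/m$
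points of $B$ above $x(p)$ there are at least $\epsilon_pm$ successive centers $q$ lying
on all the corresponding sections. These centers have $\delta_q=\delta_p$ and
$w_q=w_p$. Keeping only their terms in \eqref{cluster} gives \eqref{keyeq}.
\qed


\section{Solvable covers}\label{solv}

\subsection{Cohomology}
In this section $C$ is irreducible, $G=\pi_1(\Pbb^2\smallsetminus C)$, and
\[
\tau:=\frac{d^2}{d+d^*}\ge1\quad.
\]
All meridians are conjugate, and they generate $G$. In particular the abelianization of
$G$ is cyclic. There are $d^*$ points with vertical tangent.

\begin{prop}\label{H1}
Let $M$ be a nontrivial irreducible representation of $G$, of finite dimension over an
algebraically closed field $K$ of any characteristic. Then
\[
\dim H^1(G,M)\le(\tau-1)\dim M\quad.
\]
If $\dim M=1$ and $C$ has $\nu$ nodes, then moreover
\begin{equation}\label{rankone}
\big(1+\dim H^1(G,M)\big)(d+d^*+2\nu)\le d^2\quad.
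\end{equation}
\end{prop}

\begin{proof}
Let $m=\dim M$. Fix a meridian $\gamma$, and let $f\ge1$ be the rank of $\gamma-1$ on
$M$. Evaluation of cocycles at $\gamma$ defines a map $H^1(G,M)\to M/(\gamma-1)M$. If
its kernel has dimension $b$, then
\[
\dim H^1(G,M)\le b+m-f\quad.
\]
Represent a basis of the kernel by cocycles $z_1,\dots,z_b$ with $z_i(\gamma)=0$. Let
$G$ act on $\tilde M=M\oplus K^b$ by
\[
g\cdot(v,t)=\Big(gv+\sum_it_iz_i(g),\,t\Big)\quad,
\]
and let $V$ be the dual of $\tilde M$. Then $F(\gamma)\subseteq V$ has dimension $f$. It
annihilates $K^b$, so it meets the invariant subspace $M^\perp$ trivially. By
conjugation, all meridians $\gamma'$ have $\dim F(\gamma')=f$ and
$F(\gamma')\cap M^\perp=0$.

Every nonzero invariant subspace of $\tilde M$ contains $M$. Otherwise it would inject
into the trivial module $\tilde M/M$, and so contain a fixed vector $(v,t)$ with
$t\ne0$; then $\sum t_iz_i$ would be a coboundary. Dually, every proper invariant
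subspace of $V$ lies in $M^\perp$. Hence \eqref{ss} holds.

We have $\delta=df$, and each vertical tangent contributes $f$ to the sum in
\eqref{keyeq}. Thus
\[
f\,(d+d^*)\le\frac{d^2f^2}{m+b}\quad,
\]
that is, $m+b\le\tau f$. It follows that $\dim H^1(G,M)\le(\tau-1)f\le(\tau-1)m$.

If $m=1$, then $f=1$ and $b=\dim H^1(G,M)$. A meridian acts on $\tilde M$ with the line
$M$ as an eigenspace, for an eigenvalue $\ne1$, and fixes a complementary hyperplane.
The two meridians at a node commute, so they fix the same hyperplane. Hence
$\delta_p=2$ and $w_p=1$, and each node contributes $2$ to the sum in \eqref{keyeq}.
This gives \eqref{rankone}.
\end{proof}

\subsection{Proof of Theorem~\ref{main} (i)}
Let $s=\lceil\tau\rceil$. For every prime $\ell$ and every finite irreducible
$\Fbb_\ell[G]$-module $A$, the group of cocycles satisfies
\begin{equation}\label{Z1}
|Z^1(G,A)|\le|A|^s\quad.
\end{equation}
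If $A$ is trivial, this holds because the abelianization of $G$ is cyclic. Otherwise
$A\otimes\overline\Fbb_\ell$ is a direct sum of nontrivial irreducible modules, and
Proposition~\ref{H1} gives $|H^1(G,A)|\le|A|^{s-1}$.

Following Gasch\"utz, we argue by induction on $|Q|$. Let $A$ be a minimal normal
subgroup of $Q\ne1$. Since $Q$ is solvable, $A$ is an irreducible
$\Fbb_\ell[Q/A]$-module for some $\ell$. Choose $s$ generators of $Q/A$; they can be
lifted to $Q$ in $|A|^s$ ways.

Suppose that no lift generates $Q$. By minimality of $A$, each lift then generates a
complement of $A$, and distinct lifts generate distinct complements. Complements
correspond to cocycles, so $|Z^1(Q/A,A)|\ge|A|^s$. The projection of
$Q\cong A\rtimes Q/A$ to $A$ is a cocycle on $Q$ which does not come from $Q/A$. Hence
\[
|Z^1(G,A)|\ge|Z^1(Q,A)|>|A|^s\quad,
\]
contradicting \eqref{Z1}.
\qed

\subsection{Proof of Theorem~\ref{main} (ii)}
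Let $C$ have $\nu$ nodes and $\kappa$ cusps, so that
\[
d+d^*=d^2-2\nu-3\kappa
\]
by Pl\"ucker's formula. The number $\tau$ is unbounded on such curves. We show that it is
bounded as soon as $G$ has a solvable quotient $Q$ which is not cyclic. Since
$\tau\le d$, we may assume $d\ge15$.

The group $Q/Q'$ is cyclic, so $Q'\ne1$ and hence $Q'\ne Q''$. Let $A$ be an irreducible
quotient of the $Q/Q'$-module $Q'/Q''$. We obtain a nonabelian quotient of $Q$ which is
an extension of the cyclic group $Q/Q'$ by $A$. The action on $A$ is then nontrivial, so
$A$ has no nonzero fixed vectors and the extension splits. The projection to $A$ is a
cocycle, and it is not a coboundary, so $H^1(G,A)\ne0$. Extending scalars, we find a
nontrivial $M$ of dimension~$1$ with $H^1(G,M)\ne0$. By \eqref{rankone},
$2(d^2-3\kappa)\le d^2$, that is,
\begin{equation}\label{manycusps}
\kappa\ge\frac{d^2}6\quad.
\end{equation}

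Next we recall Langer's inequality (\cite{La}, Theorem~0.1). If $\alpha$ is rational,
$\alpha d\ge3$, and $(\Pbb^2,\alpha C)$ is log canonical, then
\[
\frac{(\alpha d-3)^2}3\le3-\alpha\,\chi(C\smallsetminus\Sing C)
+\sum_{p\in\Sing C}\big(\eorb(p)-1\big)\quad.
\]
For $\frac16<\alpha\le\frac56$ our pair is log canonical. The local orbifold Euler
number $\eorb(p)$ is at most $(1-\alpha)^2$ at a node, and equals
$\frac32(\frac56-\alpha)^2$ at a cusp (\cite{La}, (0.2.3), Theorem~9.4.2, and \S11.2).
Also, $\chi(C\smallsetminus\Sing C)=3d-d^2+\kappa$. For $\alpha=\frac15$ we obtain
\[
216\,\nu+359\,\kappa\le112\,d^2-120\,d\quad.
\]
Combining this with \eqref{manycusps},
\[
108\,(2\nu+3\kappa)\le112\,d^2-35\,\kappa\le\frac{637}6\,d^2\quad.
\]
Therefore $d+d^*\ge\frac{11}{648}d^2$, so $\tau<59$. The statement now follows
from~(i).
\qed

\begin{example}\label{sextics}
Let $C$ be a curve with nodes and cusps and Alexander polynomial $(t^2-t+1)^b$, $b\ge1$.
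Then $H^1(G,\Cbb_\psi)$ has dimension $b$ for a character $\psi$ of order $6$, and this
dimension cannot drop modulo a prime over $7$. So $G$ surjects onto
$\Fbb_7^b\rtimes\Fbb_7^*$, which requires $b+1$ generators. Zariski's sextic with six
cusps on a conic has $b=1$, $d^*=12$, and $\tau=2$. The sextic with nine cusps has
$b=3$, $d^*=3$, and $\tau=4$. In both cases the bound in Theorem~\ref{main}~(i) is
attained.
\qede\end{example}

\begin{example}\label{scroll}
Let $S\subseteq\Pbb^5$ be the Segre image of the product of $\Pbb^1$ and a nonsingular
plane curve of degree $m$. A general projection $S\to\Pbb^2$ has degree $2m$, and its
branch curve is irreducible, with only nodes and cusps (\cite{CF}). The group of this
curve has a subgroup of index $2m$ which surjects onto $\pi_1(S)$, and hence onto
$(\Zbb/2)^{(m-1)(m-2)}$. By Schreier's formula, it has a finite quotient requiring at
least $(m-1)(m-2)/2m$ generators. So solvability is needed in
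Theorem~\ref{main}~(ii).
\qede\end{example}


\section{Polar degrees of perverse sheaves}\label{perv}

\subsection{Twisted sheaves}
Let $K$ be an algebraically closed field. A constructible complex of $K$-vector spaces
on $\Cbb^{n+1}$ is {\em monodromic\/} if its cohomology sheaves are locally constant on
the orbits of $\Cbb^*$. Going once around $\Cbb^*$ defines an automorphism of such a
complex, its {\em monodromy.}

We call a monodromic perverse sheaf $\cM$ {\em twisted\/} if its monodromy is a scalar
$\lambda\ne1$. The monodromy acts trivially on the stalk and costalk at the origin, so
these vanish. Away from the origin, the Euler characteristic of the stalks of $\cM[-1]$
is the pull-back of a constructible function $\varphi_\cM$ on $\Pbb^n$. We write
$g_i(\cM)$ for $g_i(\varphi_\cM)$. Then $g_0(\cM)$ is the generic rank of $\cM$, and
$g_i(\cM)=0$ if $i$ is smaller than the codimension of the support.

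\begin{theorem}\label{twisted}
Let $\cM$ be a simple twisted perverse sheaf on $\Cbb^{n+1}$. Then the numbers
$g_i=g_i(\cM)$ are nonnegative, and $g_{i-1}g_{i+1}\le g_i^2$ for $0<i<n$.
\end{theorem}

The proof reduces to the plane by means of two operations.

\begin{lemma}\label{ops}
Let $\cM$ be a twisted perverse sheaf on $\Cbb^{n+1}$.
\begin{itemize}
\item[(i)] The restriction $\cM'$ of $\cM[-1]$ to a general hyperplane through the origin
is a twisted perverse sheaf, and $g_i(\cM')=g_i(\cM)$ for $i<n$. If $\cM$ is simple and
its support in $\Pbb^n$ has dimension $\ge2$, then $\cM'$ is simple.
\item[(ii)] The Fourier--Sato transform $\widehat\cM$ of $\cM[n+1]$ is a twisted perverse
sheaf, simple if $\cM$ is, and $g_i(\widehat\cM)=g_{n-i}(\cM)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Away from the origin the hyperplane is transversal to a stratification adapted to
$\cM$, so the shifted restriction preserves perversity and intermediate extensions. At
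the origin the stalk and costalk of $\cM'$ vanish, since its monodromy is $\lambda$. The
equality of the $g_i$ is clear from the definition.

A simple $\cM$ is the intermediate extension of an irreducible local system on the
punctured cone over a nonsingular connected locally closed set $T\subseteq\Pbb^n$. If
$\dim T\ge2$, a general hyperplane section of $T$ is connected and its fundamental group
surjects onto $\pi_1(T)$ (\cite{GM}, Part~II, \S5.1). The same then holds for the
punctured cones, and the local system remains irreducible.

(ii) The shifted Fourier--Sato transform is an equivalence between the categories of
monodromic perverse sheaves on $\Cbb^{n+1}$ and on its dual (\cite{KaS}, Theorem~3.7.9
and Proposition~10.3.18; see also \cite{Br}). It intertwines the action of $\Cbb^*$ with
the dual action, so it replaces $\lambda$ by $\lambda^{-1}$.

The stalk of $\widehat\cM$ at $\xi\ne0$ is the cohomology with compact support of
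$\cM[n+1]$ on the half-space $\operatorname{Re}\xi\le0$. The hyperplane $\xi=0$
contributes $0$ to its Euler characteristic. The rest of the half-space is the product
of the affine hyperplane $\xi=1$ and a closed half-plane minus a boundary point, and the
latter has $\chi_c=-1$. Thus
\[
\varphi_{\widehat\cM}(\xi)=(-1)^n\int_{\Pbb^n\smallsetminus\{\xi=0\}}\varphi_\cM\,d\chi\quad.
\]
Let $L'_\bullet$ be a general flag in the dual projective space, and let $p\in\Pbb^n$.
The condition $\xi(p)\ne0$ on the affine space $L'_i\smallsetminus L'_{i-1}$ is the
nonvanishing of an affine function. It defines a set of Euler characteristic $1$ if this
function is a nonzero constant, and $0$ otherwise. The first case occurs exactly for
$p\in(L'_{i-1})^\perp\smallsetminus(L'_i)^\perp$, a set of the form
$L_{n-i}\smallsetminus L_{n-i-1}$. Exchanging the order of integration gives
$g_i(\widehat\cM)=g_{n-i}(\cM)$.
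\end{proof}

\subsection{Proof of Theorem~\ref{twisted}}
By Lemma~\ref{ops}, $g_i$ is the generic rank of the transform of the restriction of
$\cM$ to a general $\Cbb^{i+1}$. So $g_i\ge0$.

For the inequality we may assume $g_{i-1}>0$ and $g_{i+1}>0$. We use induction on $n$. If
$i+1<n$, the support of $\cM$ in $\Pbb^n$ has dimension at least $n-i+1\ge3$, and we
conclude by Lemma~\ref{ops}~(i). If $i+1=n>2$, Lemma~\ref{ops}~(ii) replaces $i$ by $1$,
and we are in the previous case. This leaves $n=2$, $i=1$.

Here $\cM$ has generic rank $r=g_0>0$. The restriction of $\cM[-1]$ to a general affine
plane $\Abb^2\subseteq\Cbb^3$ is the intersection complex of an irreducible local system
on the complement of a curve $C$, with scalar monodromy at infinity. Let $V$ be the dual
of this local system, and use the notation of~\S\ref{setup}.

The integral of $\varphi_\cM$ over a general vertical line is $r-\delta$, so
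$\delta=g_0+g_1$. The integral over the small disc near a special point $p$ is
$r-\delta_p$. Integrating along the vertical lines, we get
\[
g_2=r-\delta+\sum_{p\ \mathrm{special}}\big(\varphi_\cM(p)-r+\delta_p\big)\quad.
\]
The stalk of the intersection complex at $p$ has cohomology only in degrees $-2$ and
$-1$. In degree $-2$ it is the space of local invariants, of dimension $r-w_p$. Hence
$\varphi_\cM(p)\le r-w_p$, and
\[
g_1+g_2\le\sum_{p\ \mathrm{special}}(\delta_p-w_p)\quad.
\]

Condition \eqref{ss} holds because $V$ is irreducible, and
$\epsilon_p\delta_p\ge w_p$ at every special point. Proposition~\ref{key} therefore gives
$\delta+g_1+g_2\le\delta^2/r$, that is,
\[
g_0\,(g_0+2g_1+g_2)\le(g_0+g_1)^2\quad.
\]
This says that $g_0g_2\le g_1^2$.
\qed

\subsection{Proof of Theorem~\ref{logconc}}
Choose a general linear form $h$, and a local system $K_\lambda$ of rank $1$ on $\Cbb^*$
with monodromy $\lambda\ne1$. On the open set $\{h\ne0\}\cong\Abb^n\times\Cbb^*$ of
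$\Cbb^{n+1}$, the perverse sheaf $\cP|_{\Abb^n}\boxtimes K_\lambda[1]$ is simple. Its
intermediate extension $\cM$ is simple and twisted. The hyperplane $h=0$ is transversal
to a stratification adapted to $\cP$, and $\lambda\ne1$, so the stalks of $\cM$ vanish
along it. Thus $\varphi_\cM$ equals $\varphi_\cP$ off the hyperplane, and $0$ on it. It
follows that
\[
g_i(\cM)=g_i(\varphi_\cP)+g_{i-1}(\varphi_\cP)=a_i(\cP)\quad,
\]
and Theorem~\ref{twisted} applies.
\qed

\begin{example}\label{IH}
Let $X\subseteq\Pbb^n$ be an irreducible variety. Denote by $\chi_j$ the Euler
characteristic of the intersection cohomology, with coefficients in a given field, of a
general $j$-dimensional linear section of $X$, and let $\chi_j=0$ for $j<0$. By
Theorem~\ref{logconc}, the numbers
\[
(-1)^j(\chi_j-2\chi_{j-1}+\chi_{j-2})\quad,\quad j=0,\dots,\dim X\quad,
\]
form a log-concave sequence. They do depend on the field. For the cubic surface with
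four nodes they are $3,6,8$ in characteristic $0$. In characteristic $2$ the link
$\Rbb\Pbb^3$ of each node lowers $\chi_2$ by one, and they are $3,6,4$.
\qede\end{example}

\begin{remark}
Let $F$ be a nonconstant homogeneous polynomial, let $K=\Cbb$, and let
$\lambda\in\Cbb^*$ have infinite order. The extension by zero of $F^*K_\lambda[n+1]$ is
a simple twisted perverse sheaf, and its numbers $g_i$ are the degrees of the polar map
of $F$. In this case Theorem~\ref{twisted} reduces to the inequalities of \cite{Huh}.
\qede\end{remark}


\begin{thebibliography}{BDDM}

\bibitem[AB]{AB} P.~Abramenko and K.~S.~Brown, {\em Buildings: theory and applications,}
Graduate Texts in Mathematics 248, Springer, 2008.

\bibitem[Al]{Al} P.~Aluffi, {\em Euler characteristics of general linear sections and
polynomial Chern classes,} Rend. Circ. Mat. Palermo 62 (2013), 3--26.

\bibitem[BDDM]{BDDM} D.~Brotbek, G.~Daskalopoulos, Y.~Deng, and C.~Mese, {\em Pluriharmonic
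maps into buildings and symmetric differentials,} arXiv:2206.11835.

\bibitem[Br]{Br} J.-L.~Brylinski, {\em Transformations canoniques, dualit\'e projective,
th\'eorie de Lefschetz, transformations de Fourier et sommes trigonom\'etriques,}
Ast\'erisque 140--141 (1986), 3--134.

\bibitem[CF]{CF} C.~Ciliberto and F.~Flamini, {\em On the branch curve of a general
projection of a surface to a plane,} Trans. Amer. Math. Soc. 363 (2011), 3457--3471.

\bibitem[CL]{CL} J.~I.~Cogolludo-Agust\'in and A.~Libgober, {\em Mordell--Weil groups of
elliptic threefolds and the Alexander module of plane curves,} J. Reine Angew. Math. 697
(2014), 15--55.

\bibitem[DP]{DP} A.~Dimca and S.~Papadima, {\em Hypersurface complements, Milnor fibers and
higher homotopy groups of arrangements,} Ann. of Math. 158 (2003), 473--507.

\bibitem[Ga]{Ga} W.~Gasch\"utz, {\em Die Eulersche Funktion endlicher aufl\"osbarer
Gruppen,} Illinois J. Math. 3 (1959), 469--476.

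\bibitem[GM]{GM} M.~Goresky and R.~MacPherson, {\em Stratified Morse theory,} Springer,
1988.

\bibitem[GS]{GS} M.~Gromov and R.~Schoen, {\em Harmonic maps into singular spaces and
$p$-adic superrigidity for lattices in groups of rank one,} Publ. Math. IH\'ES 76 (1992),
165--246.

\bibitem[Huh]{Huh} J.~Huh, {\em Milnor numbers of projective hypersurfaces and the
chromatic polynomial of graphs,} J. Amer. Math. Soc. 25 (2012), 907--927.

\bibitem[KaS]{KaS} M.~Kashiwara and P.~Schapira, {\em Sheaves on manifolds,} Springer, 1990.

\bibitem[Kl]{Kl} R.~Kloosterman, {\em Cuspidal plane curves, syzygies and a bound on the
MW-rank,} J. Algebra 375 (2013), 216--234.

\bibitem[KS1]{KS1} N.~Korevaar and R.~Schoen, {\em Sobolev spaces and harmonic maps for
metric space targets,} Comm. Anal. Geom. 1 (1993), 561--659.

\bibitem[KS2]{KS2} N.~Korevaar and R.~Schoen, {\em Global existence theorems for harmonic
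maps to non-locally compact spaces,} Comm. Anal. Geom. 5 (1997), 333--387.

\bibitem[Ku]{Ku} Vik.~S.~Kulikov, {\em On Chisini's conjecture,} Izv. Math. 63 (1999),
1139--1170.

\bibitem[La]{La} A.~Langer, {\em Logarithmic orbifold Euler numbers of surfaces with
applications,} Proc. London Math. Soc. 86 (2003), 358--396.

\bibitem[Li]{Li} A.~Libgober, {\em Alexander polynomial of plane algebraic curves and
cyclic multiple planes,} Duke Math. J. 49 (1982), 833--851.

\bibitem[Mo]{Mo} T.~Mochizuki, {\em Kobayashi--Hitchin correspondence for tame harmonic
bundles II,} Geom. Topol. 13 (2009), 359--455; arXiv:math/0602266.

\bibitem[No]{No} M.~V.~Nori, {\em Zariski's conjecture and related problems,} Ann. Sci.
\'Ecole Norm. Sup. 16 (1983), 305--344.

\bibitem[Pa]{Pa} D.~Panov, {\em Polyhedral K\"ahler manifolds,} Geom. Topol. 13 (2009),
2205--2252.

\bibitem[Si]{Si} C.~Simpson, {\em Formalized proof, computation, and the construction
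problem in algebraic geometry,} arXiv:math/0410224.

\bibitem[Siu]{Siu} Y.-T.~Siu, {\em The complex-analyticity of harmonic maps and the strong
rigidity of compact K\"ahler manifolds,} Ann. of Math. 112 (1980), 73--111.

\bibitem[Za]{Za} O.~Zariski, {\em On the problem of existence of algebraic functions of two
variables possessing a given branch curve,} Amer. J. Math. 51 (1929), 305--328.

\end{thebibliography}

\end{document}
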